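\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate, hyperref}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The complete mixing problem]{The complete mixing problem and a Katznelson-Tzafriri theorem for convolution powers}
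\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper determines the connected, second countable, locally compact groups on which the conclusion of the Katznelson-Tzafriri theorem holds, in the strong operator topology of $L^1$, for convolution by every aperiodic probability measure. They are the groups in which every commutator has a relatively compact conjugacy class, and the same condition characterises the validity of the Choquet-Deny theorem. Every amenable connected group which violates the condition carries a fully supported probability measure that is ergodic but not completely mixing. This answers the complete mixing problem in the negative. It also follows that the Choquet-Deny theorem fails on every simply connected nilpotent Lie group of step at least three.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Much of what is known about the long-time behaviour of the powers of an operator rests on the following result of Katznelson and Tzafriri \cite[Theorem~1]{KT86}.

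\begin{thm}\label{KT_thm}
A power-bounded operator $T$ on a complex Banach space satisfies $\|T^n(I-T)\|\to0$ as $n\to\infty$ exactly when its spectrum contains no point of the unit circle other than, possibly, the point $1$.
\end{thm}

The theorem is Tauberian in nature, in that it allows one to pass from convergence of the Ces\`aro means of $T$ to convergence of its powers. Seifert \cite{Se15} derived a quantified form of it from a Tauberian theorem for sequences, and he pointed out that this approach also applies to a single orbit whose local resolvent is well behaved near the unit circle. Rates of decay under resolvent conditions have since been studied in detail; see \cite{NS20}, \cite{PS25} and the survey \cite{BS22}. The present paper is about single orbits in the setting from which Theorem~\ref{KT_thm} arose, that of positive contractions on $L^1$ \cite{OS70}. No resolvent bound will be available, and the question is whether aperiodicity can take its place.

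Let $G$ be a second countable locally compact group, with identity $e$ and a fixed left Haar measure, and let $L^1_0(G)$ be the space of integrable functions with integral zero. A probability measure $\mu$ on $G$ defines a contraction $T_\mu f=\mu*f$ on $L^1(G)$. The measure is called \emph{ergodic} if $\frac1n\sum_{k=0}^{n-1}T_\mu^kf\to0$ for all $f\in L_0^1(G)$, and \emph{completely mixing} if $T_\mu^nf\to0$ for all such $f$. Ergodicity means that the range of $I-T_\mu$ is dense in $L_0^1(G)$, or equivalently that all bounded continuous solutions of $h(x)=\int h(sx)\,\dd\mu(s)$ are constant. Hence $\mu$ is completely mixing if and only if it is ergodic and
\begin{equation}\label{local}
\lim_{n\to\infty}\|T_\mu^n(I-T_\mu)f\|=0,\quad f\in L^1(G).
\end{equation}
An ergodic measure is \emph{adapted}, which is to say that its support generates a dense subgroup. A completely mixing measure is moreover \emph{strictly aperiodic}: its support lies in no coset of a proper closed normal subgroup. Measures with both properties will be called \emph{aperiodic}. Every measure with full support is aperiodic.

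Two long-standing questions ask whether these necessary conditions suffice. The first, known as the \emph{complete mixing problem}, asks whether every ergodic aperiodic measure is completely mixing; see \cite{Ro81}, \cite{LW95}, \cite{Ja04} and, for a recent discussion, \cite{GJR24}. If $\mu(\{e\})>0$ this follows from Theorem~\ref{KT_thm}. The answer is also positive if some power of $\mu$ is non-singular \cite{Gl76}, or if $G$ has arbitrarily small conjugation-invariant neighbourhoods of $e$ \cite{Ja04}. In general an ergodic aperiodic measure is known to be weakly mixing \cite{Cu03}.

The second question asks on which groups every adapted measure is ergodic, as it is on abelian groups by the Choquet-Deny theorem \cite{CD60}. For countable groups, and measures generating the group as a semigroup, the answer is given in \cite{FHTV19}. For nilpotent groups the theorem holds in step two, and in any step under a moment condition; see \cite{Gu73} and \cite{Jo01}. It is asserted for all nilpotent groups in \cite{Ra04}, but this assertion is disproved below.

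The main result, Theorem~\ref{main}, answers both questions for connected groups. It shows that \eqref{local} holds for all aperiodic measures if and only if the Choquet-Deny theorem holds on $G$, and that this happens if and only if
\begin{equation}\label{B}
\text{every element of $[G,G]$ has a relatively compact conjugacy class in $G$.}
\end{equation}
Here $[G,G]$ is the subgroup generated by the commutators. If $G$ is amenable and \eqref{B} fails, then by Theorem~\ref{neg} there is an ergodic measure with full support which is not completely mixing. This applies to the $ax+b$ group, to the group of rigid motions of $\RR^3$ and to all simply connected nilpotent groups of step at least three. To the best of the author's knowledge, no counterexample to the complete mixing problem was previously known on any locally compact group.

Several ingredients come from earlier work. Ergodic measures were built by successive small perturbations in \cite{KV83} and \cite{Ro81}. The use of very large increments to make a path legible from its endpoint is modelled on the `switching elements' of \cite{FHTV19}, and measures obtained by stopping a random walk appear in \cite{Wi90}. The positive result uses space-time harmonic functions as in \cite{De76} and a martingale argument of the kind found in \cite{Ra04}. There are two new ideas. One is to split the atoms at each stage so finely that no increment is repeated, which removes any need for free subsemigroups. The other is to store the information which averaging destroys in the number of steps taken.

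\section{Main results}\label{results}

\subsection{Preliminaries}

From now on $G$ is a connected, second countable, locally compact group. Both the $L^1$-norm and the total variation norm are denoted by $\|\cdot\|$. Write $\mu^n$ for convolution powers and let $A_n(\mu)=\frac1n\sum_{k=0}^{n-1}\mu^k$; the same notation is used in other Banach algebras. Since $\|A_n(\mu)*(\delta_e-A_M(\mu))\|\to0$ as $n\to\infty$,
\begin{equation}\label{sub}
\limsup_{n\to\infty}\|A_n(\mu)*f\|\le\|A_M(\mu)*f\|,\quad f\in L^1(G),\ M\ge1.
\end{equation}

Let $\M$ be the set of probability measures on $G$ with the topology of weak convergence. This topology is induced by a complete metric $d$ satisfying $d(\mu,\mu')\le\|\mu-\mu'\|$, for instance the Prokhorov metric. For $f\in L^1(G)$ the map $s\mapsto\delta_s*f$ is bounded and continuous, and hence $\mu\mapsto\mu*f$ is continuous from $\M$ to $L^1(G)$. Since convolution by a probability measure is a contraction, $\mu_1*\dots*\mu_k*f$ depends continuously on $(\mu_1,\dots,\mu_k)\in\M^k$.

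Amenability enters only through the Reiter-Glicksberg theorem \cite[Section~3.7]{Gr69}: if $G$ is amenable, $f\in L_0^1(G)$ and $\eps>0$, then $\|\phi*f\|<\eps$ for some finitely supported $\phi\in\M$.

By the Gleason-Yamabe theorem \cite[Section~4.6]{MZ55}, $G$ has a compact normal subgroup whose quotient is a Lie group. Factoring out in addition a compact connected normal subgroup of maximal dimension gives a compact normal subgroup $C$ of $G$ such that $\bar G=G/C$ is a Lie group with no non-trivial compact connected normal subgroup. Fix such a subgroup $C$. The following lemma is close to Tits' description \cite{Ti64} of the elements with relatively compact conjugacy class. A sequence in a group tends to infinity if it eventually leaves every compact set.

\begin{lem}\label{dich}
Let $D=[\bar G,\bar G]$. One of the following holds.
\begin{enumerate}[(I)]
\item $D$ is a closed vector subgroup, and it carries a Euclidean norm which is invariant under conjugation by $\bar G$.
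\item There exist a closed subgroup $P$ of $\bar G$ with $D\not\subset P$ and a sequence $(\eta_j)$ in $\bar G$ such that $\eta_j^{-1}c\eta_j\to\infty$ for every $c\in\bar G\setminus P$.
\end{enumerate}
The first alternative implies \eqref{B}, and the second implies that \eqref{B} fails.
\end{lem}

\begin{proof}
The last statement is clear because $C$ is compact. Let $\fg=\fs+\fr$ be a Levi decomposition of the Lie algebra of $\bar G$, let $\fn$ be the nilradical, and let $\fd=[\fg,\fg]$ be the Lie algebra of $D$. Recall that $[\fg,\fr]\subset\fn$. The connected subgroup with Lie algebra $\fn$ is closed. Its unique maximal torus is normal in $\bar G$ and hence trivial. This subgroup is therefore simply connected, so $\exp$ maps $\fn$ diffeomorphically onto it, and the group law is polynomial in these coordinates.

Suppose first that $[\fd,Y]\ne0$ for some $Y\in\fn$. Let $P=\{c:\Ad(c)Y=Y\}$ and $\eta_j=\exp(jY)$. Then $D\not\subset P$ and
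\begin{equation}\label{poly}
\eta_j^{-1}c\eta_jc^{-1}=\exp(-jY)\exp(j\Ad(c)Y).
\end{equation}
The logarithm of this element is a polynomial in $j$ with linear coefficient $\Ad(c)Y-Y$, so (II) holds.

Suppose next that $[\fd,\fn]=0$ and $\fs\ne0$. Since $\fs=[\fs,\fs]\subset\fd$, the Jacobi identity gives $[\fs,\fr]\subset[\fs,[\fs,\fr]]=0$. Thus $\fs$ is an ideal. It is not compact, since otherwise Weyl's theorem would give a non-trivial compact connected normal subgroup. Hence there is a non-zero $Y\in\fs$ such that $\ad Y$ is nilpotent. Define $P$ and $\eta_j$ as before. The image of \eqref{poly} under $\Ad$ is a polynomial in $j$ with linear coefficient $\ad(\Ad(c)Y-Y)$. Since $\fs$ has trivial centre, this coefficient is non-zero for $c\notin P$, and also $D\not\subset P$. So (II) holds.

It remains to consider the case in which $[\fd,\fn]=0$ and $\fg=\fr$. Then $\fd\subset\fn$ is abelian and $D=\exp\fd$ is a closed vector subgroup. If the restriction of $\Ad(\bar G)$ to $\fd$ is bounded, then (I) holds. Otherwise there exist $c_0\in D$ and a sequence $(\eta_j)$ such that $\eta_j^{-1}c_0\eta_j\to\infty$. The maps $Z_j(c)=\log(c^{-1}\eta_j^{-1}c\eta_j)$ belong to the vector space $\mathcal Z$ of smooth maps $Z:\bar G\to\fd$ satisfying
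$$Z(cc')=\Ad(c')^{-1}Z(c)+Z(c'),\quad c,c'\in\bar G.$$
Such a map is determined by its derivative at the identity, so $\mathcal Z$ is finite-dimensional. Let $E$ be the space of linear maps $\Lambda:\mathcal Z\to\fd$ for which $(\Lambda Z_j)$ is bounded, and pass to a subsequence for which the dimension of $E$ is as large as possible. Then $\Lambda Z_j\to\infty$ whenever $\Lambda\notin E$. Let $P$ be the set of $c\in\bar G$ such that evaluation at $c$ belongs to $E$. This set is closed. It is a subgroup, because it consists of those $c$ for which $(\eta_j^{-1}c\eta_j)$ is relatively compact, and it does not contain $c_0$. Hence (II) holds.
\end{proof}

\subsection{Ergodic measures which are not completely mixing}

The following theorem contains the counterexamples. Taking $f\in L_0^1(G)$ and $\eps<1$, part (a) settles the complete mixing problem and part (b) shows that the Choquet-Deny theorem fails on $G$.

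\begin{thm}\label{neg}
Suppose that $G$ does not satisfy \eqref{B}. Let $f\in L^1(G)$ with $\|f\|=1$, and let $\eps\in(0,1)$.
\begin{enumerate}[(a)]
\item There exists $\mu\in\M$ with $\supp\mu=G$ such that
$$\|T_\mu^nf\|\ge1-\eps\quad\mbox{and}\quad\|T_\mu^n(I-T_\mu)f\|\ge2-\eps,\quad n\ge0.$$
If $G$ is amenable, then $\mu$ can be chosen to be ergodic.
\item There exists $\mu\in\M$ with $\supp\mu=G$ such that
$$\|A_n(\mu)*f\|\ge1-\eps,\quad n\ge1.$$
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}[(a)]
\item In part (a) the sequence $x_n=T_\mu^n(I-T_\mu)f$ has bounded partial sums. By \cite[Theorem~2.1]{Se15} its generating function therefore has no locally integrable boundary function on the unit circle with the point $1$ removed.
\item If $\mu$ is the ergodic measure of part (a) and $0<t<1$, then $(1-t)\mu+t\delta_e$ has the same support and the same harmonic functions as $\mu$, and it is completely mixing by Theorem~\ref{KT_thm}. Thus complete mixing is not determined by the support and the harmonic functions together.
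\end{enumerate}
\end{rem}

The proof requires three lemmas. In the first, elements $x_1,\dots,x_k$, $y_1,\dots,y_r$ of $G$ are regarded as distinct letters, and a word in these letters also stands for the corresponding product in $G$. A word is \emph{simple} if no letter occurs in it twice. It is \emph{admissible} if it is simple and either it is empty or its rightmost letter is one of $y_1,\dots,y_r$.

\begin{lem}\label{sep}
Suppose that $G$ does not satisfy \eqref{B}. Let $O\subset G^k$ be non-empty and open, let $K\subset G$ be compact and let $r\ge0$. Then there exist $(x_1,\dots,x_k)\in O$ and $y_1,\dots,y_r\in G$ such that $wK\cap w'K=\emptyset$ for any two distinct admissible words $w,w'$.
\end{lem}

\begin{proof}
Alternative (II) of Lemma~\ref{dich} holds. Let $Q$ be the preimage of $P$ in $G$, and lift the elements $\eta_j$ to $G$. Then $[G,G]\not\subset Q$, and $\eta_j^{-1}c\eta_j\to\infty$ for all $c\notin Q$. In particular, $\eta_j\to\infty$.

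Let $u,u'$ be distinct simple words in $n$ variables. The relation $uQ=u'Q$ does not hold identically on $G^n$. Indeed, if some variable occurs in only one of the words, then setting all the others equal to $e$ would give $Q=G$. Otherwise some two variables occur in $u$ and $u'$ in opposite orders, and setting the rest equal to $e$ would show that $Q$ contains every commutator. Now $uP$ and $u'P$ are real-analytic maps from the connected manifold $\bar G^n$ to $\bar G/P$, so they agree only on a closed nowhere dense set. Since the quotient map $G^n\to\bar G^n$ is open, the same is true of the relation $uQ=u'Q$ on $G^n$. Call a tuple \emph{generic} if distinct simple words in its entries lie in distinct left cosets of $Q$. There are only finitely many simple words, so the generic tuples are dense.

The proof is now by induction on $r$. For $r=0$ only the empty word is admissible. Suppose the statement holds for $r$. The condition $wK\cap w'K=\emptyset$ means that $w^{-1}w'\notin KK^{-1}$, so the tuples with the required property form an open set. Choose a generic one, add the letter $y=\eta_j$, and let $w,w'$ be distinct admissible words in the enlarged alphabet. If neither contains $y$, there is nothing to prove. If just one does, then $w^{-1}w'\to\infty$ as $j\to\infty$. If both do, write $w=uyv$ and $w'=u'yv'$. When $u=u'$, the words $v,v'$ are distinct and admissible, so $wK\cap w'K=\emptyset$ by the inductive hypothesis. When $u\ne u'$, genericity gives $u^{-1}u'\notin Q$, and hence
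$$w^{-1}w'=v^{-1}\big(\eta_j^{-1}u^{-1}u'\eta_j\big)v'\to\infty,\quad j\to\infty.$$
Thus $y_{r+1}=\eta_j$ has the required property for large $j$.
\end{proof}

The second lemma does not involve the group. Given $m,N\ge1$, let $W$ be the free monoid on symbols $a_0,\dots,a_m$. Identify words with point masses in the Banach algebra $\ell^1(W)$, so that the empty word is the unit $1$. Let $q=m(N+1)$, and define the \emph{weight} to be the homomorphism $\kappa:W\to\ZZ/q\ZZ$ given by
\begin{equation}\label{weight}
\kappa(a_0)=1\quad\mbox{and}\quad\kappa(a_i)=i(N+1),\quad1\le i\le m.
\end{equation}

\begin{lem}\label{clock}
Let $p\in(0,1)$ and $\eps>0$, let $(\phi_1,\dots,\phi_m)$ be a probability vector, and let
$$\rho=\sum_{i=1}^m\sum_{\ell\ge0}\phi_i\,p(1-p)^\ell\,a_ia_0^\ell.$$
Then there exist $M\ge1$ and a finitely supported probability measure $\lambda$ on $W$, carried by words of weight $1$ whose rightmost symbol is not $a_0$, such that $\sigma=(1-p)a_0+p\lambda$ satisfies $\|A_M(\sigma)(1-\rho)\|<\eps$.
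\end{lem}

\begin{proof}
Let $\xi_1,\xi_2,\dots$ be independent random symbols with law $\nu=(1-p)a_0+p\sum_i\phi_ia_i$. For $j\in\ZZ/q\ZZ$, let $\sigma_j$ be the law of $\xi_t\cdots\xi_1$ at the first time $t\ge0$ at which this word has weight $j$. The time is almost surely finite, because every weight is attained during a run of $q$ consecutive symbols $a_0$. Clearly $\sigma_0=1$, and conditioning on $\xi_1$ gives
\begin{equation}\label{rec}
\sigma_j=(1-p)\sigma_{j-1}a_0+p\sum_{i=1}^m\phi_i\,\sigma_{j-\kappa(a_i)}a_i,\quad j\ne0.
\end{equation}

Consider the seminorm $|u|=\limsup_{n\to\infty}\|A_n(\sigma_1)u\|$ on $\ell^1(W)$. It satisfies $|uv|\le|u|\,\|v\|$ and $|\sigma_0-\sigma_1|=0$. For $1\le k\le q-1$, let
$$b_k=\max_{0\le j,j'\le k}|\sigma_j-\sigma_{j'}|=\max_{1\le j,j'\le k}|\sigma_j-\sigma_{j'}|.$$
Then $b_1=0$, and \eqref{rec} gives $b_k\le(1-p)b_{k-1}+pb_{q-1}$ for $k\ge2$. It follows that $b_{q-1}\le(1-(1-p)^{q-2})b_{q-1}$, so $b_{q-1}=0$. Thus $|\sigma_j-1|=0$ for all $j$, and \eqref{rec} with $j=1$ shows that $|1-\nu|=0$. Since
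$$(1-\nu)\sum_{\ell\ge0}(1-p)^\ell a_0^\ell=1-\rho,$$
there exists $M\ge1$ such that $\|A_M(\sigma_1)(1-\rho)\|<\eps$.

By \eqref{rec}, $\sigma_1=(1-p)a_0+p\lambda_1$ for a probability measure $\lambda_1$ carried by words of the required kind. Take $\lambda$ to be $\lambda_1$ conditioned on a sufficiently large finite set.
\end{proof}

The third lemma is the inductive step. It shows that a lower bound which holds up to time $N$ can be prolonged to any later time $N'$ by a small change in the measure. It is essential that $M$ does not depend on $N'$. For $F\in L^1(G)$, let
$$\Delta_N(\mu,F)=\min\bigg\{\Big\|\sum_{\ell=0}^Nc_\ell\,\mu^\ell*F\Big\|:c_\ell\ge0,\ \sum_{\ell=0}^Nc_\ell=1\bigg\},$$
which is a continuous function of $\mu\in\M$.

\begin{lem}\label{step}
Suppose that $G$ does not satisfy \eqref{B}. Let $\F$ be a finite set of compactly supported unit vectors in $L^1(G)$, and let $\U$ be a neighbourhood of $\mu\in\M$. Let $p,\eps\in(0,1)$ and $N\ge1$ be such that $(1-p)^N\le\eps$.
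\begin{enumerate}[(a)]
\item Let $f\in L_0^1(G)$ with $\|f\|\le1$. There exists $M\ge1$ with the following property. For every $N'>N$ there exist $\alpha\in\U$ and $\mu'\in\M$ such that $\mu'\ge(1-p)\alpha$,
\begin{equation}\label{step1}
\|(\mu')^{N'}*F\|>\|\mu^N*F\|-5\eps,\quad F\in\F,
\end{equation}
and, if $G$ is amenable,
\begin{equation}\label{step2}
\|A_M(\mu')*f\|<2\eps.
\end{equation}
\item For every $N'>N$ there exist $\alpha\in\U$ and $\mu'\in\M$ such that $\mu'\ge(1-p)\alpha$ and
$$\Delta_{N'}(\mu',F)>\Delta_N(\mu,F)-5\eps,\quad F\in\F.$$
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $G$ is amenable, apply the Reiter-Glicksberg theorem to the function $\sum_{\ell\ge0}p(1-p)^\ell\mu^\ell*f\in L_0^1(G)$. This gives a probability measure $\sum_{i=1}^m\phi_i\delta_{g_i}$ such that the inequality
\begin{equation}\label{open1}
\bigg\|\sum_{i=1}^m\sum_{\ell\ge0}\phi_i\,p(1-p)^\ell\,\alpha_i*\alpha_0^\ell*f\bigg\|<\eps
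\end{equation}
holds for $(\alpha_0,\alpha_1,\dots,\alpha_m)=(\mu,\delta_{g_1},\dots,\delta_{g_m})$. If $G$ is not amenable, take $m=1$ and $g_1=e$, and disregard \eqref{open1}. Let $M$, $\lambda$ and $\sigma$ be given by Lemma~\ref{clock}. Now let $N'>N$, and let $L$ be $2N'$ times the greatest length of a word in the support of $\sigma$.

By continuity, \eqref{open1} and the conditions $\alpha_0\in\U$ and
\begin{equation}\label{open2}
\|\alpha_i*\alpha_0^\ell*F\|>\|\mu^N*F\|-\eps,\quad1\le i\le m,\ 0\le\ell\le N,\ F\in\F,
\end{equation}
all hold on an open neighbourhood of $(\mu,\delta_{g_1},\dots,\delta_{g_m})$. For all large $r$ this neighbourhood contains tuples of the form
$$\alpha_i=\frac1r\sum_{t=1}^r\delta_{x_{i,t}},\quad0\le i\le m.$$
Fix such an $r$ with $L^2/r\le\eps$, and let $O$ be a non-empty, open, relatively compact set of points $(x_{i,t})$ for which the resulting tuple lies in the neighbourhood. Let $K_0$ be a compact set containing $e$, all coordinates of points of $O$ and the supports of the members of $\F$. Apply Lemma~\ref{sep} with $K=K_0^{N+2}$ to obtain $(x_{i,t})\in O$ and $y_1,\dots,y_r$, and let $\beta=\frac1r\sum_t\delta_{y_t}$.

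The substitution
$$a_0\mapsto\alpha_0,\qquad a_i\mapsto\beta*\alpha_i,\quad1\le i\le m,$$
extends to a contractive unital homomorphism from $\ell^1(W)$ into the measure algebra of $G$. Let $\mu'$ and $\lambda'$ be the images of $\sigma$ and $\lambda$, and let $\alpha=\alpha_0$, so that $\mu'=(1-p)\alpha_0+p\lambda'$. Writing $A_M(\sigma)=A_M(\sigma)(1-\rho)+A_M(\sigma)\rho$ and using Lemma~\ref{clock} and \eqref{open1} gives \eqref{step2}.

To prove \eqref{step1}, expand according to the rightmost factor $\lambda'$:
\begin{equation}\label{expand}
(\mu')^n=(1-p)^n\alpha_0^n+\sum_{\ell=0}^{n-1}p(1-p)^\ell\,(\mu')^{n-\ell-1}*\lambda'*\alpha_0^\ell.
\end{equation}
Take $n=N'$ and discard the terms in which the exponent of $\alpha_0$ exceeds $N$. Their total mass is $(1-p)^{N+1}\le\eps$. For $\ell\le N$, the measure $(\mu')^{N'-\ell-1}*\lambda'$ is a convex combination of images of words in $W$ of weight $N'-\ell$, each with rightmost symbol $a_i$ for some $i\ge1$. In the image of such a word, keep the rightmost factor $\alpha_i$ and expand all other factors into point masses. The result is an average of measures $\delta_w*\alpha_i$. Here $w$ is a word of length at most $L$ in the letters $x_{j,t}$ and $y_t$, and its rightmost letter is one of the $y_t$. Each letter is chosen independently and uniformly from $r$ possibilities, so $w$ is admissible except with probability at most $L^2/r\le\eps$. Discard also the terms for which $w$ is not admissible.

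Give $x_{j,t}$ the weight $\kappa(a_j)$ and $y_t$ the weight $0$. In every remaining term,
$$\kappa(w)+i(N+1)+\ell\equiv N'\pmod q.$$
For $1\le i\le m$ and $0\le\ell\le N$, the numbers $i(N+1)+\ell$ are distinct modulo $q$. Hence $w$ determines both $i=i(w)$ and $\ell=\ell(w)$, and
$$(\mu')^{N'}=\sum_wc_w\,\delta_w*\alpha_{i(w)}*\alpha_0^{\ell(w)}+\omega,$$
where the sum is over distinct admissible words, $c_w\ge0$, and $\omega$ is a positive measure of mass $1-\sum_wc_w\le2\eps$. After convolution with $F\in\F$ the term indexed by $w$ is supported in $wK$, and these sets are disjoint. Therefore
\begin{align*}
\|(\mu')^{N'}*F\|&\ge\sum_wc_w\big\|\alpha_{i(w)}*\alpha_0^{\ell(w)}*F\big\|-\|\omega\|\\
&\ge\min_{i,\ell}\|\alpha_i*\alpha_0^\ell*F\|-2\|\omega\|,
\end{align*}
and \eqref{step1} follows from \eqref{open2}.

(b) No weights are needed here. Proceed as above with $L=N'$ and with the single measure $\alpha=\alpha_0=\frac1r\sum_t\delta_{x_{0,t}}$, requiring that $\alpha_0\in\U$ and that $\Delta_N(\alpha_0,F)>\Delta_N(\mu,F)-\eps$ for $F\in\F$. Let $\mu'=(1-p)\alpha_0+p\beta$, so that \eqref{expand} holds with $\lambda'=\beta$. For each $n\le N'$, discard the terms in which the exponent of $\alpha_0$ exceeds $N$, expand $(\mu')^{n-\ell-1}*\beta$ into point masses, and discard the words which are not admissible. The first term of \eqref{expand}, if retained, corresponds to the empty word. Any convex combination of the measures $(\mu')^n$, $0\le n\le N'$, then takes the form
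$$\sum_w\delta_w*\sum_{\ell=0}^Nc_{w,\ell}\,\alpha_0^\ell+\omega,$$
where $w$ runs over the admissible words, $c_{w,\ell}\ge0$, $\omega\ge0$ and $\|\omega\|\le2\eps$. Since the sets $wK$ are disjoint, its convolution with $F$ has norm at least $\Delta_N(\alpha_0,F)-2\|\omega\|$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{neg}]
By approximation it may be assumed that $f$ has compact support. Since $G$ is not compact, there exists $g\in G$ such that $\|f-\delta_g*f\|=2$. Let $\F=\{f,\frac12(f-\delta_g*f)\}$ and $\eps_k=2^{-k}\eps/40$ for $k\ge0$. Let $(f_k)_{k\ge0}$ be a sequence in the unit ball of $L_0^1(G)$ every tail of which is dense in that ball. Let $(\psi_k)_{k\ge0}$ be non-zero, non-negative, continuous functions of compact support such that every non-empty open set contains the support of one of them.

(a) Set $\mu_0=\delta_g$. Choose $p_0\in(0,1)$ so small that $d(\mu,\delta_g)\le10p_0$ implies $\|\mu*f-\delta_g*f\|\le\eps/2$, and choose $N_0\ge1$ with $(1-p_0)^{N_0}\le\eps_0$. Suppose that $\mu_k$, $p_k$, $N_k$ and $M_0,\dots,M_{k-1}$ have been found, with $(1-p_k)^{N_k}\le\eps_k$ and $\int\psi_j\,\dd\mu_k>0$ for $j<k$. Let $\U$ be the neighbourhood of $\mu_k$ consisting of those $\alpha$ such that $d(\alpha,\mu_k)<p_k$ and, for all $j<k$,
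$$\int\psi_j\,\dd\alpha>(1-p_k)\int\psi_j\,\dd\mu_k,\qquad\big\|\big(A_{M_j}(\alpha)-A_{M_j}(\mu_k)\big)*f_j\big\|<p_k.$$

Lemma~\ref{step}(a), applied to $\mu_k$, $p_k$, $\eps_k$, $N_k$ and $f_k$, provides an integer $M_k$. Set $p_{k+1}=p_k/(2M_k)$, choose $N_{k+1}>N_k$ with $(1-p_{k+1})^{N_{k+1}}\le\eps_{k+1}$, and let $\alpha$ and $\mu'$ be given by the lemma for $N'=N_{k+1}$. Finally let $\mu_{k+1}=(1-t)\mu'+t\delta_x$, where $\psi_k(x)>0$ and $t\in(0,p_k)$ is so small that the strict inequalities in the lemma remain true with $\mu_{k+1}$ in place of $\mu'$. Then $\mu_{k+1}\ge(1-p_k)^2\alpha$, so $\|\mu_{k+1}-\alpha\|\le4p_k$. Hence $d(\mu_{k+1},\mu_k)\le5p_k$ and, for $j<k$,
\begin{gather}
\int\psi_j\,\dd\mu_{k+1}\ge(1-p_k)^3\int\psi_j\,\dd\mu_k,\label{full}\\
\big\|\big(A_{M_j}(\mu_{k+1})-A_{M_j}(\mu_k)\big)*f_j\big\|\le5M_jp_k.\label{drift}
\end{gather}

Since $\sum_kp_k\le2p_0$, the measures $\mu_k$ converge to some $\mu\in\M$ with $d(\mu,\delta_g)\le10p_0$. By \eqref{full}, $\int\psi_j\,\dd\mu>0$ for all $j$, so $\supp\mu=G$. For $F\in\F$ and $n\ge0$, \eqref{step1} gives
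$$\|\mu^n*F\|=\lim_{k\to\infty}\|\mu_k^n*F\|\ge\liminf_{k\to\infty}\|\mu_k^{N_k}*F\|\ge1-5\sum_{k\ge0}\eps_k=1-\frac\eps4.$$
This proves the first estimate. The second follows because
$$\|T_\mu^n(I-T_\mu)f\|\ge\|\mu^n*(f-\delta_g*f)\|-\|\mu*f-\delta_g*f\|\ge2-\eps.$$

Now suppose that $G$ is amenable. Since $\sum_{k>j}p_k\le p_j/M_j$, it follows from \eqref{step2} and \eqref{drift} that $\|A_{M_j}(\mu)*f_j\|\le2\eps_j+5p_j$. By \eqref{sub}, every $F$ in the unit ball of $L_0^1(G)$ satisfies
$$\limsup_{n\to\infty}\|A_n(\mu)*F\|\le\inf_{j\ge0}\big(2\eps_j+5p_j+\|F-f_j\|\big)=0.$$
Thus $\mu$ is ergodic.

(b) Carry out the same construction with Lemma~\ref{step}(b), taking $M_k=1$ throughout. The limit $\mu$ again has full support. It is convenient now to start from $g=e$ and $\F=\{f\}$, so that $\Delta_{N_0}(\mu_0,f)=1$. Then, for $n\ge1$,
$$\|A_n(\mu)*f\|=\lim_{k\to\infty}\|A_n(\mu_k)*f\|\ge\liminf_{k\to\infty}\Delta_{N_k}(\mu_k,f)\ge1-\frac\eps4,$$
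which completes the proof.
\end{proof}

\subsection{A mixing theorem}

When \eqref{B} holds, aperiodicity alone is sufficient for complete mixing.

\begin{thm}\label{pos}
If $G$ satisfies \eqref{B}, then every aperiodic probability measure on $G$ is completely mixing.
\end{thm}

\begin{proof}
Let $\mu$ be aperiodic, with support $S$. The image of $\mu$ in any quotient of $G$ by a closed normal subgroup is again aperiodic. Let $\HH$ be the Banach space, under the supremum norm, of uniformly bounded sequences $h=(h_n)_{n\ge0}$ of continuous functions on $G$ such that
$$h_n(x)=\int h_{n+1}(sx)\,\dd\mu(s),\quad x\in G,\ n\ge0,$$
and such that $\|R_gh-h\|_\infty\to0$ as $g\to e$, where $(R_gh)_n(x)=h_n(xg)$. Then $R$ is a continuous isometric representation of $G$ on $\HH$, and it commutes with the shift $\theta h=(h_{n+1})_{n\ge0}$.

It suffices to show that $h_0$ is constant for every $h\in\HH$. Indeed, suppose that $f\in L^1_0(G)$ and that $\|T_\mu^kf\|\ge c>0$ for all $k$. Choose unit vectors $u_k\in L^\infty(G)$ with $\langle T_\mu^kf,u_k\rangle\ge c$. Along a suitable subsequence of the indices $k$, each of the sequences $(T_\mu^*)^{k-n}u_k$ has a weak$^*$ limit $v_n$. Then $T_\mu^*v_{n+1}=v_n$ and $\langle f,v_0\rangle\ge c$. For every $\varphi\in L^1(G)$, the functions $h_n(x)=\langle\delta_x*\varphi,v_n\rangle$ define an element of $\HH$. If $h_0$ is always constant, then $v_0$ is translation-invariant and hence constant, which contradicts $\langle f,v_0\rangle\ne0$. Note also that if $h_0$ is constant for all $h\in\HH$, then shifting shows that $h_n(x)$ depends on neither $x$ nor $n$.

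Let $s_1,s_2,\dots$ be independent with law $\mu$, let $Y_n=s_n\cdots s_1$, and fix $h\in\HH$. For each $x$ the sequence $h_n(Y_nx)$ is a bounded martingale. The functions $x\mapsto h_n(yx)$, for $n\ge0$ and $y\in G$, are equicontinuous. Hence, almost surely, $h_n(Y_n\,\cdot)$ converges locally uniformly to a continuous function $\Phi_h$, and $\EE\Phi_h(x)=h_0(x)$. By orthogonality of martingale increments,
$$\sum_{n\ge0}\EE\int|h_{n+k}(wY_nx)-h_n(Y_nx)|^2\,\dd\mu^k(w)\le k\|h\|_\infty^2,\quad k\ge1.$$
Apply this to a countable dense set of points $x$. It follows that, almost surely, $h_{n+k}(wY_n\,\cdot)\to\Phi_h$ locally uniformly for all $k\ge1$ and $\mu^k$-almost all $w$. Suppose that $w$ and $w'$ have this property for the same $k$. Since $w'Y_nx=wY_n(Y_n^{-1}w^{-1}w'Y_n)x$,
\begin{equation}\label{limit}
\text{every limit point of $(Y_n^{-1}w^{-1}w'Y_n)_{n\ge0}$ lies in $H$,}
\end{equation}
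where $H$ is the random closed subgroup $\{c\in G:\Phi_h(c\,\cdot)=\Phi_h\}$. The argument now proceeds in three stages.

Suppose first that $G$ is abelian. Then \eqref{limit} with $k=1$ shows that $H$ contains $S^{-1}S$. By aperiodicity $H=G$, so $h_0$ is constant.

Suppose next that $G=\bar G$. Then alternative (I) of Lemma~\ref{dich} holds, so the orthogonal maps $v\mapsto Y_n^{-1}vY_n$ of $D$ have a limit point $\iota$. If $(s,t,u)$ has law $\mu\otimes\mu\otimes\mu^k$, then $w=tsu$ and $w'=stu$ both have law $\mu^{k+2}$, and $w^{-1}w'\in D$. By \eqref{limit} and continuity, $H\supset\iota(D_0)$, where $D_0$ is the closed subgroup of $D$ generated by the elements
$$u^{-1}(ts)^{-1}(st)u,\quad s,t\in S,\ u\in S^k,\ k\ge0.$$
Clearly $s^{-1}D_0s\subset D_0$ for $s\in S$. The inverse of an orthogonal map is a limit of its positive powers, so also $sD_0s^{-1}\subset D_0$. Since $\mu$ is adapted, $D_0$ is normal in $G$. The elements of $S$ commute modulo $D_0$, so $G/D_0$ is abelian and $D_0=D$. Thus $H\supset D$ almost surely, and $h_0$ is constant on cosets of $D$. The same applies to $\theta^nh$ for every $n$. Hence $h$ descends to the abelian group $G/D$, and it is constant by the first stage.

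Finally, consider the general case. By the second stage applied to $G/C$, every element of $\HH$ which is fixed by $R_c$ for all $c\in C$ is constant. Given $h,h'\in\HH$, let
$$h''_n(x)=\EE\int_C\Phi_{\theta^nh}(xc)\,\overline{\Phi_{\theta^nh'}(xc)}\,\dd c,$$
where $\dd c$ is normalised Haar measure. The Markov property and the compactness of $C$ show that $h''\in\HH$. It is fixed by $C$, so it is equal to a constant, denoted by $(h|h')$. This is an inner product on $\HH$, since $(h|h)=0$ forces $\Phi_{\theta^nh}=0$ for all $n$ and hence $h=0$. Moreover, $h''_n(Y_n)$ is the conditional expectation of $\int_C\Phi_h\overline{\Phi_{h'}}\,\dd c$ given $s_1,\dots,s_n$. Letting $n\to\infty$ gives
\begin{equation}\label{inner}
\int_C\Phi_h(c)\,\overline{\Phi_{h'}(c)}\,\dd c=(h|h')\quad\text{almost surely}.
\end{equation}

Let $\tau$ be an irreducible representation of $C$, with character $\chi_\tau$, and let $\HH_\tau$ be the range of the projection $(\dim\tau)\int_C\overline{\chi_\tau(c)}R_c\,\dd c$. For $h\in\HH_\tau$ the restriction of $\Phi_h$ to $C$ lies in the corresponding subspace of $L^2(C)$, which has dimension $(\dim\tau)^2$. By \eqref{inner} this bounds the size of any orthonormal set in $\HH_\tau$, so $\HH_\tau$ is finite-dimensional. It is invariant under $\theta$. It is also invariant under $G$, because conjugation by the connected group $G$ fixes $\chi_\tau$. The bounded representation $R$ on $\HH_\tau$ is unitary for a suitable inner product.

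Let $V=\int R_s\,\dd\mu(s)$, acting on $\HH_\tau$. Suppose that $Vh=\zeta h$, where $h\ne0$ and $|\zeta|=1$. By strict convexity $R_sh=\zeta h$ for all $s\in S$. Since $\mu$ is adapted, $G$ acts on $h$ by a character. This character is constant on $S$, so it is trivial by aperiodicity. Therefore $V$ has spectral radius less than $1$ on the orthogonal complement of the $G$-invariant vectors. This complement contains the range of $R_x-I$, so for $h\in\HH_\tau$ and $x\in G$,
$$h_0(x)-h_0(e)=\big(V^n(R_x-I)\theta^nh\big)_0(e)\to0,\quad n\to\infty.$$
Thus $h_0$ is constant. By the Peter-Weyl theorem the spaces $\HH_\tau$ span a dense subspace of $\HH$, and the proof is complete.
\end{proof}

\subsection{The Katznelson-Tzafriri theorem for convolution operators}

Theorems~\ref{neg} and~\ref{pos} combine to give the characterisation announced in Section~\ref{intro}.

\begin{thm}\label{main}
Let $G$ be a connected, second countable, locally compact group. The following are equivalent.
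\begin{enumerate}[(i)]
\item For every aperiodic probability measure $\mu$ on $G$ and every $f\in L^1(G)$, $\|T_\mu^n(I-T_\mu)f\|\to0$ as $n\to\infty$.
\item Every aperiodic probability measure on $G$ is completely mixing.
\item Every adapted probability measure on $G$ is ergodic.
\item $G$ is amenable, and every ergodic aperiodic probability measure on $G$ is completely mixing.
\item Every element of $[G,G]$ has a relatively compact conjugacy class in $G$.
\end{enumerate}
The equivalence remains valid if \textup{(i)--(iv)} are restricted to measures with full support.
\end{thm}

\begin{proof}
Suppose that (v) holds. Then (ii) holds by Theorem~\ref{pos}, and (i) follows because $(I-T_\mu)f\in L_0^1(G)$. By Lemma~\ref{dich} the group $G/C$ is solvable, so $G$ is amenable and (iv) holds. If $\mu$ is adapted, then $\nu=\frac12(\delta_e+\mu)$ is aperiodic. Hence every $f\in L^1_0(G)$ is the limit of the functions $f-T_\nu^nf$, which lie in the range of $I-T_\mu$. This proves (iii).

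If (v) fails, apply Theorem~\ref{neg} to a unit vector $f\in L_0^1(G)$. Part (a) shows that (i), (ii) and (iv) fail, and part (b) shows that (iii) fails, even for measures with full support.
\end{proof}

\begin{ex}
In a simply connected nilpotent Lie group only the central elements have relatively compact conjugacy classes, as can be seen from \eqref{poly}. The conditions of Theorem~\ref{main} therefore hold exactly when the step is at most two. In every higher step Theorem~\ref{neg}(b) gives a fully supported measure with a non-constant bounded continuous harmonic function. This contradicts the main statement of \cite{Ra04}, and it shows that the moment condition in \cite{Gu73} cannot be omitted.

The conditions hold for the motion group $\RR^2\rtimes SO(2)$, whose commutators are translations. They fail for $\RR^d\rtimes SO(d)$ when $d\ge3$, since the commutator subgroup then contains non-trivial rotations. They also fail for the $ax+b$ group, in which a non-zero translation has arbitrarily large conjugates.
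\end{ex}

\begin{rem}
\begin{enumerate}[(a)]
\item The convergence in (i) need not hold in operator norm, so there is in general no uniform rate. If $\mu$ is uniformly distributed on three rationally independent real numbers, then $\mu$ is aperiodic on $\RR$. However, $\mu^n$ and $\mu^{n+1}$ are mutually singular, and hence $\|T_\mu^n(I-T_\mu)\|=2$ for all $n\ge0$.
\item Connectedness cannot be dropped from Theorem~\ref{main}, since (iv) holds for every countable amenable group by \cite{Gl76}. No characterisation is claimed here for disconnected groups.
\end{enumerate}
\end{rem}

\end{document}
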